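# Asymptotics in sparse directed exponential random graph models with dependent edges and arbitrary degree parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exponential random graph models are usually fitted to one sparse network, with terms that make the edges dependent. Asymptotic theory for models with degree parameters has relied on independent dyads or on known subpopulations that limit the dependence. We remove both restrictions. For local sufficient statistics and arbitrary in- and out-degree effects, we estimate the structural parameters by a logistic regression on random degree-preserving switches. Whenever its observed information is large, the estimator is consistent and its studentized error is asymptotically standard normal. No bound on the parameters and no mixing condition is needed. For the model with reciprocity, geometrically weighted shared partners, transitive triples and homophily, we prove that the information is large in a range that includes bounded average degree with nonvanishing clustering. The resulting rates are minimax optimal for bounded degrees.

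## 1. Introduction

Social, communication and biological networks tend to be sparse and to have very unequal degrees. They also contain far more mutual ties and triangles than the degrees explain. Exponential random graph models (ERGMs) [13, 19, 20, 26] are the standard tool for separating these effects. Only one network is typically observed, and it is difficult to justify the standard errors reported for the fitted coefficients.

The theory is well developed when the degrees are the only sufficient statistics. Chatterjee, Diaconis and Sly [8] proved consistency in the undirected case. Yan, Leng and Zhu [29] proved consistency and asymptotic normality in the directed case. They left reciprocity open, and they excluded triangles and similar terms because of degeneracy and the negative results of [7, 25]. Later work added covariates [16, 21] and reciprocity [11], but kept the dyads independent.

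For dependent edges, Stewart and Schweinberger [28] obtained convergence rates when known subpopulations control the dependence. Results for dense ERGMs with finitely many parameters appear in [10, 23]. Chakraborty, van der Hofstad and den Hollander [5] obtained consistent estimators in a particular sparse model built on the number of vertices in triangles.

In this paper we give confidence intervals for dependence parameters from one sparse network with unrestricted degree effects. The main theorem assumes only that the sufficient statistics are local. Its guarantee applies whenever an information matrix, computed from the data, is large. It therefore covers coefficients that diverge with the network size, as they must if a sparse graph is to be clustered, and it covers phase transitions. We then prove that the information is large in a standard specification. To our knowledge, no central limit theorem was previously available for transitivity coefficients in sparse ERGMs with degree parameters and no known subpopulations.

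We now define the model. Let $A=(a_{ij})$ be the adjacency matrix of a directed graph on $\{1,\dots,n\}$ without loops. Its out-degrees are $d_i=\sum_j a_{ij}$ and its in-degrees are $b_j=\sum_i a_{ij}$. We assume

$$
P(A)\ \propto\ h(\mathbf d,\mathbf b)\exp\{\theta^\top T(A)\},\qquad \theta\in\mathbb R^p. \tag{1.1}
$$

The dimension $p$ is fixed, while $\theta$, $T$ and the unknown function $h\ge0$ may change arbitrarily with $n$. The choice $h=\exp(\alpha^\top\mathbf d+\beta^\top\mathbf b)$ with $\theta=0$ is the binary model of [29]. Taking $T$ to be the number of mutual dyads gives the $p_1$ model [18]. A general $h$ also absorbs star counts, geometrically weighted degrees, and random sender and receiver effects. The parameter of interest is $\theta$.

Section 2.1 introduces the estimator. Section 2.2 treats general local statistics, and Section 2.3 treats the model with reciprocity, transitivity and homophily. Section 3 discusses the results. All proofs are in the Appendix.

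## 2. Main results

### 2.1. Notation and preparations

Choose integers $\Delta,R\ge2$, which may depend on $n$. Call vertex $i$ *low* if $d_i+b_i\le\Delta$, and a *hub* otherwise. Let $A^\circ$ be the subgraph induced by the low vertices, and let $m$ be its number of arcs. Distances are measured in $A^\circ$, ignoring directions.

We condition on the bi-degree sequence and on all arcs incident with hubs. On the set $\Omega$ of graphs compatible with this information, $P(A)\propto\exp\{\theta^\top T(A)\}$. The results of Section 2.2 hold along every sequence of conditioning values, and hence also unconditionally.

A *switch* $s$ consists of two tails $i,k$ and two heads $j,l$, all low and distinct. We write $S=\{i,j,k,l\}$. The switch is *available* at $A$ if

$$
(a_{ij},a_{kl},a_{il},a_{kj})\in\{(1,1,0,0),\ (0,0,1,1)\}.
$$

In that case $sA$ is obtained by exchanging the two patterns. Otherwise $sA=A$. Each switch is thus an involution of $\Omega$. Put

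$$
D_sf(A)=f(sA)-f(A),\qquad z_s=D_sT.
$$

Our only assumption on the statistics is the following, for some $L\ge 1$.

**(L)** For all $s$ and $A\in\Omega$, we have $|z_s(A)|\le L$. Moreover, $z_s(A)=z_s(A')$ whenever $A'\in\Omega$ has the same arcs as $A$ at every vertex within distance $R$ of $S$ in $A$.

Set $K=\max(L,\Delta^R)$. Mutual dyads, sums of bounded arc covariates, counts of connected three-vertex subgraphs, and edgewise shared-partner statistics with bounded weights all satisfy (L) with $R=2$ and $L=O(\Delta)$. This is true however large the hubs are. If there are no hubs, the count of any fixed connected subgraph satisfies (L) with $K$ polynomial in $\Delta$.

An available switch is *near* if its two present arcs are within distance $R$ of each other, and *far* otherwise. Define

$$
q_s(A)=\begin{cases}1,&s\text{ near},\\ 1/m,&s\text{ far},\\ 0,&s\text{ unavailable}.\end{cases}
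$$

Two scales are used because a given short cycle can be broken by order $m$ switches, whereas a given short path can be closed by only a few. For available $s$, and $\sigma(x)=e^x/(1+e^x)$, let

$$
\eta_s(\vartheta)=\vartheta^\top z_s+\log\frac{q_s(sA)}{q_s(A)},\qquad
\sigma_s(\vartheta)=\sigma(\eta_s(\vartheta)),\qquad w_s(\vartheta)=q_s\sigma_s(\vartheta).
$$

Fix $\nu>0$. Given $A$, draw independent $N_s\sim\mathrm{Poisson}(\nu q_s)$. The estimator $\hat\theta$ maximizes the concave function

$$
\ell(\vartheta)=-\frac1\nu\sum_sN_s\log\{1+e^{\eta_s(\vartheta)}\}. \tag{2.1}
$$

This is a logistic regression with offsets. For bounded $K$, its expected number of rows is $O(m)$.

Write $\tilde U=\nabla\ell$, $\tilde J=-\nabla^2\ell$ and $\hat J=\tilde J(\hat\theta)$. The conditional means of $\tilde U$ and $\tilde J$ given $A$ are

$$
U=-\sum_sw_sz_s,\qquad J=\sum_sw_s(1-\sigma_s)z_sz_s^\top.
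$$

We also need

$$
G=\frac12\sum_sw_sz_s(D_sU)^\top,\qquad H=\sum_sw_s\sigma_sz_sz_s^\top.
$$

All of these are functions of $\vartheta$, evaluated at the true $\theta$ when no argument is shown. For a deterministic vector $v=v_n\ne0$, put $\hat G=G(\hat\theta)$ and

$$
\hat s^2=\big|v^\top\hat J^{-1}\hat G\hat J^{-1}v\big|+\frac1\nu\,v^\top\hat J^{-1}v,
\qquad t_n=\frac{v^\top(\hat\theta-\theta)}{\hat s}. \tag{2.2}
$$

The first term of $\hat s^2$ accounts for the randomness of the graph, and the second for the sampling of switches. Both are computable in polynomial time, without simulating from (1.1).

For a family $f=(f_s)$ of functions on $\Omega$, write $\langle f\rangle=\sum_sw_sf_s$.

**Proposition 1.** *The expectation $\mathbb E\langle f\rangle$ is unchanged when $f_s(A)$ is replaced by $f_s(sA)$. If $\psi_s(sA)=-\psi_s(A)$ for all $s$ and $A$, then for every function $F$,*

$$
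\mathbb E[\langle\psi\rangle F]=-\tfrac12\,\mathbb E\langle\psi\,DF\rangle. \tag{2.3}
$$

In particular, $\mathbb EU=0$ and $\mathbb EUU^\top=\mathbb EG$ exactly, for every $h$ and $\theta$.

### 2.2. General local statistics

Let $\lambda_n$ be a deterministic sequence such that

$$
\lambda_n/K^{\gamma}\to\infty, \tag{2.4}
$$

where $\gamma$ is a sufficiently large absolute constant. For bounded $K$, this says only that $\lambda_n\to\infty$. Define the observable event

$$
\mathcal E_n=\{\hat\theta\text{ exists and }\lambda_{\min}(\hat J)\ge\lambda_n\}.
$$

The information is random, and its eigenvalues may have different orders. We therefore measure everything relative to

$$
B=Q+rI,\qquad Q=J+H=\langle zz^\top\rangle,\qquad r=\lambda_n^{1/2}.
$$

For vectors put $|x|_*=|B^{-1/2}x|$ and $|x|_B=|B^{1/2}x|$. For matrices put $|M|_*=\|B^{-1/2}MB^{-1/2}\|$, using the operator norm.

In this subsection and its proofs, $C$ denotes a quantity $C_0K^{\gamma_0}$. Here $\gamma_0$ is absolute, and $C_0$ depends only on $p$, $\nu$ and any test function in use. Finitely many exponents occur, and $\gamma$ is chosen so that $Cr^{-1/2}\to0$ for each of them.

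The first lemma shows that one switch has little effect on these matrices.

**Lemma 1.** *Assume* (L) *and* (2.4). *For large $n$ and every available $s$, we have $\frac12B(A)\preceq B(sA)\preceq2B(A)$. There are functions $0\le Y_s\le Cr^{-1/2}$ such that*

$$
|D_sU|_*\le CY_s,\qquad |D_sJ|_*+|D_sH|_*\le CY_s^2,\qquad
|D_sG|_*\le Cr^{-1/2}(Y_s+m^{-1/2}).
$$

*Moreover, $\Lambda=\langle Y^2\rangle^{1/2}$ satisfies $\mathbb E\Lambda^2\le C$ and $|G|_*\le C\Lambda$.*

**Lemma 2.** *Under the same assumptions,*

$$
\mathbb E|U|_*^2+\mathbb E|\tilde U|_*^2\le C,\qquad
\mathbb E|H-J|_*^2+\mathbb E|\tilde J-J|_*^2\le C/r.
$$

These two lemmas yield consistency.

**Theorem 1.** *Consider any sequence of models* (1.1) *satisfying* (L), *and assume* (2.4).

(i) *On $\mathcal E_n$, the estimator is unique, $\hat J=(1+o_p(1))J$ in the positive semidefinite order, and*

$$
(\hat\theta-\theta)^\top\hat J(\hat\theta-\theta)=O_p(K^\gamma).
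$$

*In particular, $|\hat\theta-\theta|=o_p(1)$ on $\mathcal E_n$.*

(ii) *If $P\{\lambda_{\min}(J)\ge2\lambda_n\}\to1$, then $P(\mathcal E_n)\to1$.*

We turn to the limit distribution. Under phase coexistence, $J$ and $G$ need not concentrate. What we use instead is that they vary slowly along switches. Define

$$
\xi_0=\frac{B^{-1}v}{(v^\top B^{-1}v)^{1/2}},\qquad
\xi=\frac{\xi_0}{\{|\xi_0^\top G\xi_0|+1/(2\nu)\}^{1/2}},\qquad
X=\xi^\top U,\qquad \kappa=\xi^\top G\xi.
$$

**Proposition 2.** *Under* (L) *and* (2.4), *the sequence $(X,\kappa)$ is tight. Every subsequential limit has the form $(\kappa_\infty^{1/2}Z,\kappa_\infty)$, where $\kappa_\infty\in[0,1]$ is independent of $Z\sim N(0,1)$.*

The sampling of switches supplies the remaining variance $1-\kappa_\infty$. This gives the main result.

**Theorem 2.** *Consider any sequence of models* (1.1) *satisfying* (L), *and assume* (2.4). *There are random variables $t_n^*\Rightarrow N(0,1)$ such that $t_n=t_n^*+o_p(1)$ on $\mathcal E_n$. Consequently, for every $x>0$,*

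$$
\limsup_{n\to\infty}P(\mathcal E_n\cap\{|t_n|>x\})\le P(|Z|>x).
$$

*If $P(\mathcal E_n)\to1$, then $t_n\Rightarrow N(0,1)$. For bounded $K$, we also have $\hat s^2=O_p(v^\top\hat J^{-1}v)$ on $\mathcal E_n$.*

**Remark 1.** The theorem holds along every sequence, so it is uniform in $h$, $\theta$ and the degrees. Suppose one reports the interval $v^\top\hat\theta\pm1.96\,\hat s$ only when $\mathcal E_n$ occurs. The probability of reporting an interval that misses $v^\top\theta$ is then at most $0.05+o(1)$, even in a degenerate model.

### 2.3. Reciprocity, transitivity and homophily

We now prove that $\mathcal E_n$ occurs in a standard specification. Let $\bar A$ be the simple undirected graph underlying $A$. For an edge $e$ of $\bar A$, let $\mathrm{sp}(e)$ be the number of triangles containing it. The geometrically weighted edgewise shared-partner statistic [19, 26] with decay $\tau$ is

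$$
W=\sum_{e\in\bar A}g_{\mathrm{sp}(e)},\qquad g_k=e^\tau\{1-(1-e^{-\tau})^k\}\quad(k\ge1),\qquad g_0=0.
$$

We fix $\tau\in[0,1/2]$. Suppose the vertices belong to two observed groups, and take

$$
\begin{aligned}
T_1&=\sum_{i<j}a_{ij}a_{ji}, & T_2&=W/3,\\
T_3&=\sum_{i,j,k}a_{ij}a_{jk}a_{ik}, & T_4&=\#\{\text{arcs within a group}\}.
\end{aligned}\tag{2.5}
$$

The groups enter only through the homophily term and do not restrict the dependence.

Call a vertex a *source leaf* if $(d_i,b_i)=(1,0)$, a *sink leaf* if $(d_i,b_i)=(0,1)$, and *branching* if $\min(d_i,b_i)\ge2$. For constants $c_1,C_1>0$, assume the following.

**(D)** $\sum_i(d_i+b_i)^2\le C_1n$, and each group contains at least $c_1n$ vertices of each of the three kinds.

**(P)** $0\le\theta_1,\theta_2\le\log n+C_1$ and $|\theta_3|,|\theta_4|\le C_1$.

In this subsection, probabilities are conditional on a bi-degree sequence satisfying (D), so $h$ plays no role. We fix $R\ge2$ and a sufficiently large constant $\Delta=\Delta(c_1,C_1)$. The constants $c,C>0$ do not depend on $n$. Put

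$$
(I_1,I_2,I_3,I_4)=(e^{\theta_1},\,e^{\theta_2},\,e^{\theta_2},\,n).
$$

The next lemma rules out a collapse into cliques.

**Lemma 3.** *Under* (D) *and* (P), *the number $E_2$ of edges with $\mathrm{sp}(e)\ge2$ is $o_p(n)$.*

**Lemma 4.** *Under* (D) *and* (P), *with probability tending to one, $J\succeq c\,\mathrm{diag}(I_1,\dots,I_4)$. If $\theta_1,\theta_2=\log n+O(1)$, then with probability tending to one there are also at least $cn$ mutual dyads and at least $cn$ triangles.*

Combining Lemma 4 with Theorems 1 and 2 gives the following.

**Theorem 3.** *In model* (2.5), *assume* (D), (P) *and $\min(\theta_1,\theta_2)\to\infty$. Then $\hat\theta$ exists and is unique with probability tending to one, and*

$$
|\hat\theta_k-\theta_k|=O_p(I_k^{-1/2}),\qquad k=1,\dots,4.
$$

*Moreover, $t_n\Rightarrow N(0,1)$ for every sequence of nonzero vectors $v$.*

These rates cannot be improved for bounded degrees. Let $\mathbf e_k$ denote the $k$th coordinate vector.

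**Theorem 4.** *In model* (2.5), *assume* (D), (P) *and bounded maximum degree. For large $n$, every $k$ and every estimator $\check\theta_k$,*

$$
\sup_{0\le t\le1}P_{\theta+t\mathbf e_k}\big(|\check\theta_k-\theta_k-t|\ge cI_k^{-1/2}\big)\ge\tfrac14.
$$

*Without the bound on the maximum degree, the same holds with $I_k$ replaced by $n$.*

**Remark 2.** For bounded degrees satisfying (D), and within (P), locally uniformly consistent estimation of $\theta$ is therefore possible if and only if $\theta_1,\theta_2\to\infty$. The case $\theta_1,\theta_2=\log n+O(1)$ has nonvanishing reciprocity and clustering. For reciprocity this is the scaling of [22]. In that case all four coefficients are estimated at the optimal rate $n^{-1/2}$, even with hubs. Submodels, such as the sparse $p_1$ model, are covered by taking a principal submatrix in Lemma 4.

*Comparison to earlier methods.* Removing degree effects by comparing two configurations on four vertices is the idea of the tetrad logit [16, 21]. Gao, Li and Xu [14] use suitably isolated tetrads for identification and conditional logit estimation in a strategic equilibrium model. Pelican and Graham [24] condition on degrees to test the hypothesis of no interaction.

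Estimating equations derived from Markov generators go back to Baddeley [2]; see [12] for ERGMs with local dependence. Logistic regression against random perturbations of the data appears in [3, 4], and the two-part variance in (2.2) has an analogue in [3]. Identity (2.3) is Stein's exchangeable-pair identity [27], used for pseudolikelihood in [6].

Studentized limit theorems that allow phase transitions were proved by Comets and Janžura [9] on lattices, and by Deb [10] for more general fields. The former uses fixed neighborhoods. The latter requires bounds on the influence of one variable on the others that hold over all configurations, together with a positive variance. Here the neighborhoods are part of the random graph, and the coefficients may diverge. The two-scale weights $q_s$ and Lemma 1 address these difficulties, and sampling the switches removes the need for a variance condition.

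## 3. Summary and discussion

We have shown that one sparse network supports valid inference on dependence parameters under arbitrary degree effects, provided the observed information is large. Theorem 4 shows that some information condition is unavoidable.

Several questions remain. We have not optimized $\gamma$, so the cutoff $\Delta$ can grow only as a small power of $n$, and dense graphs are not covered. The rates in Theorem 3 are optimal in the cases described, but we do not claim that the asymptotic variance is minimal. The degree parameters are eliminated and not estimated. The restriction $\tau\le1/2$ is used only in Section 2.3; Theorems 1 and 2 hold for any decay. Finally, the results are asymptotic, and we have not examined finite-sample accuracy by simulation.

## Appendix: Proofs of theorems

### A.1. Preliminaries

**Proof of Proposition 1.** For available $s$, put $x=P(A)q_s(A)$ and $y=P(sA)q_s(sA)$. Then $\sigma_s(A)=y/(x+y)$, so

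$$
P(A)w_s(A)=\frac{xy}{x+y}=P(sA)w_s(sA).
$$

This proves the first claim. It also gives $\mathbb E[\langle\psi\rangle F]=-\mathbb E\sum_sw_s\psi_sF(sA)$. Averaging the two sides gives (2.3). ∎

We record two facts about locality.

First, a ball of radius $4R$ contains at most $C$ vertices. An available switch is determined by its two present arcs. Each arc has at most $C$ near partners and at most $m$ far partners. Hence

$$
\sum_{s:\,i\in S}q_s\le C\quad\text{for every }i,\qquad \sum_sq_s\le Cm. \tag{A.1}
$$

Second, the distance from any vertex to $S$ is the same in $A$ and $sA$, since a shortest path to $S$ uses no arc inside $S$. If $\mathrm{dist}(S,S')>R$, then $q_{s'}$, $z_{s'}$ and $\eta_{s'}$ are the same at $A$ and at $sA$.

Write $s\sim s'$ if $\mathrm{dist}(S,S')\le4R$. This relation is symmetric and is the same at $A$ and $sA$. By (A.1), $\sum_{s'\sim s}q_{s'}\le C$. We will also use

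$$
|z_s|_*\le Lr^{-1/2},\qquad \langle|z|_*^2\rangle=\mathrm{tr}(B^{-1}Q)\le p. \tag{A.2}
$$

**Proof of Lemma 1.** Each of $U,J,H,Q$ is a sum over switches $s'$, and applying $s$ changes only terms with $s'\sim s$. In particular, $\|D_sQ\|\le C\le r/2$ for large $n$. This proves the comparison of $B(A)$ and $B(sA)$.

Define

$$
y_s(A)^2=\sum_{s'\sim s}w_{s'}|z_{s'}|_*^2,\qquad Y_s(A)=y_s(A)+y_s(sA),
$$

where each $y_s$ uses the norm belonging to its own argument. By (A.2), $Y_s\le Cr^{-1/2}$. Bound the changed terms separately at $A$ and at $sA$. This gives $|D_sJ|_*+|D_sH|_*\le CY_s^2$ and, by the Cauchy–Schwarz inequality, $|D_sU|_*\le CY_s$.

Interchanging sums gives

$$
\langle y^2\rangle=\sum_{s'}w_{s'}|z_{s'}|_*^2\sum_{s\sim s'}w_s\le C.
$$

Proposition 1 then gives $\mathbb E\Lambda^2\le4\,\mathbb E\langle y^2\rangle\le C$. Also $|G|_*\le C\langle|z|_*Y\rangle\le C\Lambda$.

It remains to bound $D_sG$. Split $G=\frac12\sum_{s'}w_{s'}z_{s'}(D_{s'}U)^\top$ according to whether $s'\sim s$. Since $|D_{s'}U|_*\le Cr^{-1/2}$, the terms with $s'\sim s$, evaluated at $A$ and at $sA$, contribute at most $Cr^{-1/2}Y_s$.

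Now let $s'\not\sim s$. The two switches commute, and $w_{s'}z_{s'}$ is unchanged by $s$. The balls of radius $R$ around $S$ and $S'$ are the same in the four graphs $A,sA,s'A,ss'A$, and they are more than $2R$ apart.

A switch $s''$ contributes to $D_sD_{s'}U$ only if it meets both balls. A near switch has diameter at most $R+2\le2R$. So in any of the four graphs where $s''$ is available, it is far and has one present arc meeting each ball. There are at most $C$ such switches, each of weight $1/m$. Thus $|D_sD_{s'}U|_*\le Cr^{-1/2}/m$.

By (A.1) and (A.2), the terms with $s'\not\sim s$ contribute at most

$$
Cr^{-1/2}m^{-1}\langle|z|_*\rangle\le Cr^{-1/2}m^{-1/2}.\qquad∎
$$

**Proof of Lemma 2.** Take $F=B^{-1}U$. Lemma 1 gives $|D_sF|_B\le C(Y_s+Y_s^2|U|_*)$. Apply (2.3) coordinatewise with $\psi=z$, and use (A.2):

$$
\mathbb E|U|_*^2=\tfrac12\mathbb E\langle z^\top DF\rangle
\le C\,\mathbb E[\Lambda(1+|U|_*)]\le C+C(\mathbb E|U|_*^2)^{1/2}.
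$$

The space $\Omega$ is finite, so this implies $\mathbb E|U|_*^2\le C$. Given $A$, the covariance of $\tilde U$ is $H/\nu\preceq B/\nu$. This gives the bound for $\tilde U$.

Next, $\Psi=H-J=\langle\psi\rangle$ with $\psi_s=(2\sigma_s-1)z_sz_s^\top$. This family is antisymmetric because $\sigma_s(sA)=1-\sigma_s(A)$. Take $F=B^{-1}\Psi B^{-1}$. Since $|\Psi|_*\le1$, Lemma 1 gives $\|B^{1/2}(D_sF)B^{1/2}\|\le CY_s^2$. By (2.3),

$$
\mathbb E\,\mathrm{tr}(\Psi B^{-1}\Psi B^{-1})\le C\,\mathbb E\langle|z|_*^2Y^2\rangle\le C/r.
$$

Finally, independence of the $N_s$ gives $\mathbb E[|\tilde J-J|_*^2\mid A]\le\nu^{-1}\langle|z|_*^4\rangle\le C/r$. ∎

### A.2. Proofs of Theorems 1 and 2

#### A.2.1. Proof of Theorem 1

By Lemma 2, each of $J$, $H$ and $\tilde J$ differs from $Q/2$ by $O_p(Cr^{-1/2})$ in $|\cdot|_*$. With probability tending to one, therefore,

$$
\tilde J\preceq B\preceq3(\tilde J+rI). \tag{A.3}
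$$

Since $|\sigma''|\le\sigma'$ and $|z_s|\le L$, we have the standard comparison (see [1])

$$
e^{-L|\vartheta-\vartheta'|}\tilde J(\vartheta')\preceq\tilde J(\vartheta)\preceq e^{L|\vartheta-\vartheta'|}\tilde J(\vartheta'). \tag{A.4}
$$

Suppose that $\hat\theta=\theta+tu$ is a maximizer, with $t\ge0$ and $|u|=1$. Suppose also that

$$
a:=\max(u^\top\tilde Ju,\ u^\top\hat Ju)\ge\lambda_n.
$$

Applying (A.4) at the appropriate end of the segment gives

$$
u^\top\tilde U=\int_0^tu^\top\tilde J(\theta+xu)u\,dx\ge e^{-1}a\min(t,1/L).
$$

By (A.3), the left side is at most $(6a)^{1/2}|\tilde U|_*$. Hence $a^{1/2}\min(t,1/L)=O_p(C)$. By (2.4), the minimum equals $t$ with probability tending to one, so

$$
at^2=O_p(C),\qquad t=O_p(C\lambda_n^{-1/2}). \tag{A.5}
$$

On $\mathcal E_n$ we have $a\ge\lambda_n$, so (A.5) gives the bound in (i). Uniqueness follows from concavity and $\hat J\succ0$. By (A.3)–(A.5), $B\succeq\lambda_nI/2$ on $\mathcal E_n$, except with vanishing probability. Thus $|rI|_*\le2/r$, and

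$$
|J-B/2|_*+\sup_{0\le x\le t}|\tilde J(\theta+xu)-B/2|_*=O_p(Cr^{-1/2})\quad\text{on }\mathcal E_n. \tag{A.6}
$$

This completes (i).

Under the hypothesis of (ii), $B\succeq J\succeq2\lambda_nI$ with probability tending to one. Both $J$ and $\tilde J$ then equal $(1+o_p(1))B/2$. With probability tending to one, simultaneously for all unit vectors $u$,

$$
u^\top\tilde U(\theta+u/L)\le|u|_B|\tilde U|_*-\frac{|u|_B^2}{3eL}<0.
$$

So a maximizer exists, and it has $a\ge\lambda_n$. Now (A.4) and (A.5) give $\hat J=(1+o_p(1))J$, which proves (ii). ∎

#### A.2.2. Proof of Theorem 2

**Proof of Proposition 2.** Put $X_0=\xi_0^\top U$ and $\kappa_0=\xi_0^\top G\xi_0$, and note that $|\xi_0|_B=1$. At a fixed $A$, change coordinates so that $B(A)=I$, and rescale $v$ to unit length. Then $\xi_0$ is a Lipschitz function of $B$ on $\{\frac12I\preceq B\preceq2I\}$. Lemma 1 therefore gives

$$
|D_s\xi_0|_B\le CY_s^2,\qquad
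|D_s\kappa_0|\le C\{Y_s^2\Lambda+r^{-1/2}(Y_s+m^{-1/2})\},
$$

and

$$
|D_sX_0-\xi_0^\top D_sU|\le CY_s^2(1+|U|_*).
$$

Let $f(x,k)$ be bounded and uniformly Lipschitz in $k$, with $f_x$ and $f_{xx}$ bounded. Put $F=\xi_0f(X_0,\kappa_0)$. Taylor's formula shows that $D_sF$ differs from $\xi_0f_x(X_0,\kappa_0)\,\xi_0^\top D_sU$, in $|\cdot|_B$, by at most

$$
Cr^{-1/2}\{Y_s(1+|U|_*+\Lambda)+m^{-1/2}\}.
$$

Insert this into $\mathbb E[U^\top F]=\frac12\mathbb E\langle z^\top DF\rangle$. We have $\langle|z|_*Y\rangle\le C\Lambda$ and $\langle|z|_*\rangle\le Cm^{1/2}$. Lemmas 1 and 2 then yield

$$
\big|\mathbb E[X_0f(X_0,\kappa_0)]-\mathbb E[\kappa_0f_x(X_0,\kappa_0)]\big|
\le Cr^{-1/2}\,\mathbb E[1+\Lambda(1+|U|_*+\Lambda)]\le Cr^{-1/2}.
$$

Let $\omega(k)=\{|k|+1/(2\nu)\}^{-1/2}$. Take $f(x,k)=\omega(k)\,\phi(\omega(k)x,\omega(k)^2k)$, where $\phi$ is smooth on $\mathbb R\times[-1,1]$ and $\phi,\phi_x,\phi_{xx},x\phi_x,\phi_k$ are bounded. This $f$ meets the requirements above, so

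$$
\mathbb E[X\phi(X,\kappa)]-\mathbb E[\kappa\phi_x(X,\kappa)]\to0. \tag{A.7}
$$

Since $|\kappa|\le1$, the choice $\phi=x/\sqrt{1+x^2}$ proves tightness.

Pass to a subsequential limit in (A.7), using compactly supported $\phi$. For almost every $k$, the conditional law $\mu_k$ of the limit of $X$, given $\kappa_\infty=k$, solves $k\mu_k'+x\mu_k=0$ in the sense of distributions. For $k>0$, the only probability solution is $N(0,k)$. For $k=0$, it is the point mass at zero. For $k<0$, there is none. ∎

**Proof of Theorem 2.** Let $Z'$ be an independent standard normal variable, and set

$$
t_n^*=\xi^\top\tilde U+\{r/(2\nu)\}^{1/2}|\xi|\,Z'.
$$

Given $A$, the variable $\xi^\top(\tilde U-U)$ is a compensated Poisson sum. Its jumps are at most $Cr^{-1/2}$, and its variance is $\xi^\top H\xi/\nu\le2$. The conditional characteristic function of $t_n^*-X$ is therefore $\exp(-x^2V/2)+o(1)$, where

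$$
V=\frac{\xi^\top(H+rI/2)\xi}{\nu}=\frac{|\xi|_B^2}{2\nu}+o_p(1)=1-|\kappa|+o_p(1).
$$

The second equality uses Lemma 2. By Proposition 2, along each convergent subsequence,

$$
\mathbb Ee^{ixt_n^*}\to\mathbb E\,e^{-x^2\kappa_\infty/2}\,e^{-x^2(1-\kappa_\infty)/2}=e^{-x^2/2}.
$$

Thus $t_n^*\Rightarrow N(0,1)$.

Now work on $\mathcal E_n$. Since $B\succeq\lambda_nI/2$ with probability tending to one, the term containing $Z'$ is $o_p(1)$. Integrating the Hessian from $\theta$ to $\hat\theta$ and using (A.6) gives

$$
|\hat\theta-\theta-2B^{-1}\tilde U|_B=O_p(Cr^{-1/2}). \tag{A.8}
$$

To compare $\hat G$ with $G$, write

$$
G=-\frac12\sum_s\sum_{s'\sim s}w_sz_s\{(w_{s'}z_{s'})(sA)-(w_{s'}z_{s'})(A)\}^\top.
$$

After expanding the braces, the norms $|\cdot|_*$ of the terms sum to at most $C\Lambda$. Replacing $\theta$ by $\hat\theta$ multiplies each weight, at any graph, by a factor between $e^{-L|\hat\theta-\theta|}$ and $e^{L|\hat\theta-\theta|}$. Hence $|\hat G-G|_*=O_p(C\lambda_n^{-1/2})$. Together with (A.6), this gives

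$$
\hat s^2=4\,v^\top B^{-1}v\,\{|\kappa_0|+1/(2\nu)+O_p(Cr^{-1/2})\}. \tag{A.9}
$$

By (A.8) and (A.9), $t_n=\xi^\top\tilde U+o_p(1)=t_n^*+o_p(1)$. The last assertion follows from (A.9) and $|\kappa_0|\le C\Lambda$. ∎

### A.3. Proofs of Theorems 3 and 4

Let $m_0$ be the total number of arcs. Under (D), $m_0\asymp n$ and $0\le T_k\le Cn$ for every $k$. Put $\rho=1-e^{-\tau}$, so that $0\le\rho<0.394$ and $g_k=1+\rho+\dots+\rho^{k-1}$.

#### A.3.1. Proof of Theorem 3

**Proof of Lemma 3.** We bound a weighted count of graphs from above, and the number of graphs from below.

*Upper bound.* Give the edges of $\bar A$ independent uniform arrival times. Call an edge *closing* if it is the last edge to arrive in some triangle. The $k$ triangles on an edge use disjoint pairs of other edges. An edge with $\mathrm{sp}(e)=k$ is therefore closing with probability

$$
\pi_k=1-\int_0^1(1-x^2)^k\,dx.
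$$

We have $\pi_1=1/3=g_1/3$, and

$$
3\pi_2=1.4,\qquad 3\pi_3>1.62,\qquad 3\pi_k>1.78\quad(k\ge4).
$$

In comparison, $g_2<1.394$, $g_3<1.55$ and $g_k<1.65$ for all $k$. The expected number of closing edges is thus at least $W/3+\delta E_2$, with $\delta=1/500$.

Consider undirected graphs with $m'\le m_0$ edges and at most $C_1n$ paths of length two. Build such a graph one edge at a time. At each step there are at most $n^2$ possible edges, and at most $C_1n$ of them are closing. Give each closing step weight $n$. Jensen's inequality over the orderings yields

$$
\sum_{\bar A}n^{W/3+\delta E_2}\le\frac{(n^2+C_1n^2)^{m'}}{m'!}\le C^nn^{m'}.
$$

Each such graph underlies at most $3^{m'}$ digraphs, and those with $m_0$ arcs have $T_1=m_0-m'$. Summing over $m'$ gives

$$
\sum_An^{T_1+T_2+\delta E_2}\le C^nn^{m_0}, \tag{A.10}
$$

where the sum is over digraphs with the given bi-degree sequence.

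*Lower bound.* Fix one such digraph, and let $k=\lceil\log n\rceil$. By (D), only $o(n)$ arcs meet a vertex of total degree greater than $k$. Leave those arcs unchanged. Greedily color the other $m_1=m_0-o(n)$ arcs with $2k$ colors, so that arcs of the same color are vertex-disjoint.

For each color in turn, rematch its tails to its heads, avoiding the arcs currently present in the other colors. Each tail has at most $k$ forbidden heads, and the original matching is admissible. We use M. Hall's theorem [17]: if $t$ sets, each of size at least $u\le t$, have a system of distinct representatives, then they have at least $u!$ such systems. A color with $t$ arcs thus has at least $((t-k)_+)!$ admissible matchings.

Each resulting digraph has at most $(2k)^{m_1}$ colorings. Also $\prod_{j\le2k}u_j!\ge(\sum_ju_j)!/(2k)^{\sum_ju_j}$ for nonnegative integers $u_j$. The number of digraphs with the given degrees is therefore at least

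$$
\frac{(m_1-2k^2)!}{(2k)^{2m_1}}=n^{m_0-o(n)}. \tag{A.11}
$$

By (P), $C^{-n}\le e^{\theta^\top T}\le C^nn^{T_1+T_2}$. Now (A.10) and (A.11) give $\mathbb E\,n^{\delta E_2}\le n^{o(n)}$. Markov's inequality completes the proof. ∎

The next lemma says that a local pattern which is created at a high rate must be common.

**Lemma 5.** *Consider a property of a low vertex $u$ that is determined, on $\Omega$, by the arcs at vertices within distance $4$ of $u$. Let $N$ be the number of vertices having the property, and let*

$$
\mathcal C=\sum_sw_s\,\#\{u:\ u\text{ lacks the property at }A\text{ and has it at }sA\}.
$$

*Then $\mathcal C\le CN+O_p(n^{1/2})$.*

**Proof.** We have $\langle DN\rangle=\mathcal C-\mathcal D$, where $\mathcal D$ is the corresponding rate of losing the property. By (A.1), $\mathcal D\le CN$.

The family $D_sN$ is antisymmetric and bounded, and it is determined by the arcs at vertices within distance $8$ of $S$. By (A.1) again, one switch changes $\langle DN\rangle$ by at most $C$. Taking $F=\langle DN\rangle$ in (2.3) gives $\mathbb E\langle DN\rangle^2\le Cm\le Cn$. ∎

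**Proof of Lemma 4.** Call a low vertex *usable* if it has no hub as a neighbor. Switches preserve this property. At most $2C_1n/\Delta$ vertices are not usable. For large $\Delta$, each group therefore contains at least $c_1n/2$ usable vertices of each kind, and $m\asymp n$. All lower bounds on random counts below hold with probability tending to one.

*Step 1: stars.* Fix a group and one of the three kinds of vertex. Call an arc at $u$ *finished* if its other endpoint is a leaf of that group. Let $N^{(j)}$ count the usable vertices of this group and kind with at most $j$ unfinished arcs. Then $N^{(\Delta)}\ge cn$.

Take such a vertex $u$ with exactly $j\ge1$ unfinished arcs. By Lemma 3, after discarding $o_p(n)$ vertices we may assume that no triangle through $u$ shares an edge with another triangle. Choose an unfinished arc, say $u\to x$. Incoming arcs are treated symmetrically, using source leaves.

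There are at least $cn$ arcs $y\to l$, with $l$ a usable sink leaf of the group, that form a far switch with $u\to x$. The switch produces $u\to l$ and $y\to x$, and it leaves $u$ with $j-1$ unfinished arcs.

We claim that $\eta_s\ge-C$. Removing $y\to l$ does not affect $T_1$ or $T_2$, and adding arcs cannot decrease them. Removing $u\to x$ has one of three effects:

- if the arc is reciprocated, it lowers $T_1$ by one and leaves $T_2$ unchanged;
- if it is unreciprocated and lies in a triangle, it lowers $T_2$ by one and leaves $T_1$ unchanged;
- otherwise it changes neither.

In the first two cases, $u$ and $x$ remain within distance two, so the reverse switch is near. The offset $\log m$ then compensates for the loss of at most $\log n+C_1$. In the third case the offset is nonnegative. The remaining terms of $\eta_s$ are bounded. This proves the claim, and so $w_s\ge c/m$.

Lemma 5 now gives

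$$
N^{(j-1)}\ge c\,(N^{(j)}-N^{(j-1)})-o_p(n).
$$

After $\Delta$ steps, $N^{(0)}\ge cn$. For source leaves, this gives $cn$ isolated arcs within each group. For branching vertices, it gives $cn$ star components lying entirely in the first group.

*Step 2: paths.* Take two of these stars, with centers $u$ and $u'$. Switch an outgoing arc of $u$ with an incoming arc of $u'$. This creates $u\to u'$ and an isolated arc. The switch and its reverse are far, and $z_s=0$, so $w_s=1/(2m)$.

There are $cn^2$ such switches. By Lemma 5, there are $cn$ tree components in the first group that consist of two branching centers $u\to u'$ and their leaves. Joining these with stars in the same way gives $cn$ tree components with three centers $u\to u'\to u''$.

*Step 3: informative switches.* In these components, switch an arc from one center to a leaf with an arc from a leaf to another center. We can thereby create $u'\to u$ in a component with two centers. In a component with three centers, we can create $u''\to u$ or $u\to u''$. The corresponding vectors $z_s$ are

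$$
(1,0,0,0),\qquad(0,1,0,0),\qquad(0,1,1,0).
$$

Each of these switches is near. Its reverse is far, because the two leaves form a separate component. Thus $q_s=1$ and $\eta_s=\theta^\top z_s-\log m$. By (P), $\sigma_s(1-\sigma_s)$ is at least $ce^{\theta_1}/n$ for the first type, and at least $ce^{\theta_2}/n$ for the other two. Each type occurs at least $cn$ times.

Finally, switch an isolated arc in one group with an isolated arc in the other. There are $cn^2$ such switches, each with $q_s=1/m$, $z_s=(0,0,0,-2)$ and $|\eta_s|\le C$. Summing the four contributions proves the bound on $J$.

If $\theta_1,\theta_2=\log n+O(1)$, the switches above create mutual dyads and triangles at total rate at least $cn$. Apply Lemma 5 to the properties of lying in a mutual dyad, or in a triangle, of $A^\circ$. This proves the last assertion. ∎

**Proof of Theorem 3.** Here $K$ is bounded. Take $\lambda_n=\exp\{\min(\theta_1,\theta_2)/2\}$. Lemma 4 and Theorem 1(ii) give $P(\mathcal E_n)\to1$. The rates follow from Theorem 1(i) and Lemma 4, and normality follows from Theorem 2. ∎

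#### A.3.2. Proof of Theorem 4

We first show that $\mathbb ET_k\le CI_k$ when the degrees are bounded. This is clear for $k=4$.

To *detach* an arc $u\to x$, switch it with an arc into a sink leaf at distance greater than two from it in $\bar A$. There are at least $cn$ choices. This removes $u\to x$ and creates no mutual dyad or triangle. Given the resulting graph and the pair $(u,x)$, the operation can be undone in at most $C$ ways.

Detaching an arc of a mutual dyad multiplies the probability of the graph by at least $ce^{-\theta_1}$. It leaves $u$ and $x$ adjacent, so each resulting graph arises in at most $Cn$ ways. Double counting gives $cne^{-\theta_1}\mathbb ET_1\le Cn$, which is the bound for $k=1$.

For triangles, let $\mathrm{loss}(e)$ be the decrease in $W$ when the edge $e$ is deleted from $\bar A$. Summing over the edges that lie in triangles gives

$$
\sum_e\mathrm{loss}(e)=\sum_e\big\{g_{\mathrm{sp}(e)}+2\,\mathrm{sp}(e)\,\rho^{\mathrm{sp}(e)-1}\big\}.
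$$

The summand on the right equals $3$ when $\mathrm{sp}(e)=1$. It equals $1+5\rho<3$ when $\mathrm{sp}(e)=2$. Otherwise it is at most $(1-\rho)^{-1}+6\rho^2<3$. The average loss is therefore at most $3$. With bounded degrees the loss takes finitely many nonnegative values, so a fixed positive fraction of these edges have loss at most $3$.

Detach the one or two arcs of such an edge $\{u,x\}$. The number of choices times the probability ratio is at least $cne^{-\theta_2}$ for one arc. For two arcs it is at least $cn^2e^{-\theta_1-\theta_2}\ge cne^{-\theta_2}$. Afterwards $u$ and $x$ still have a common neighbor, so each resulting graph arises in at most $Cn$ ways.

Double counting shows that the expected number of edges in triangles is at most $Ce^{\theta_2}$. Both $T_2$ and $T_3$ are bounded by a constant multiple of that number, which gives the bounds for $k=2,3$.

These bounds hold uniformly along the segment $\theta+t\mathbf e_k$, $0\le t\le1$. Divide the segment into $M$ equal parts. The symmetrized Kullback–Leibler divergence between neighboring grid points is $M^{-1}$ times the increment of $\mathbb ET_k$. The increments sum to at most $CI_k$, so some neighboring pair has divergence at most $CI_k/M^2$.

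Choose $M\asymp I_k^{1/2}$ so that this is at most $1/2$. By Pinsker's inequality, the two laws are within total variation distance $1/2$. Under one of them, any estimator has error at least $1/(2M)$ with probability at least $1/4$. Without a bound on the maximum degree, the same argument applies with $\mathbb ET_k\le Cn$. ∎
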